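\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\vZ}{\mathbf{Z}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Hom}{Hom}
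\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dist}{dist}

\title{Exceptional Collections and Stokes Matrices\\
for Fano Manifolds with Torus Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every Fano manifold on which a torus acts with finitely many
fixed points has a full exceptional collection, and that it satisfies the
first part of Dubrovin's conjecture. When quantum multiplication by $c_1$
has distinct eigenvalues, we also identify the Stokes matrix with the Gram
matrix of such a collection. The collection is obtained by applying
Hartogs' theorem in a space of stability conditions.
\end{abstract}

\section{Introduction}

The genus-zero Gromov-Witten invariants of a Fano manifold $X$ deform the
cup product on $H^*(X;\bC)$ into a family of products, the big quantum
cohomology. For $h\in H^2(X;\bC)$, let $\star$ be the member of this family
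in which a curve class $\beta$ has weight $e^{-h\cdot\beta}$. It defines
the differential equation
\begin{equation}\label{eq:qde}
 z\frac{d\Phi}{dz}=\Bigl(\frac{c_1(X)\star}{z}-\mu\Bigr)\Phi ,
\end{equation}
where $\mu$ is the grading operator. Suppose that the eigenvalues
$\kappa_i$ of $c_1(X)\star$ are distinct, and choose an admissible
direction, that is, one parallel to no $\kappa_i-\kappa_j$. Then there is a
normalized basis of solutions which behave like $e^{-\kappa_i/z}$ on a
sector of angle greater than $\pi$ around this direction. The Stokes matrix
$S$ compares the bases for two opposite directions.

The following conjecture goes back to Kontsevich and was formulated by
Dubrovin \cite{Du}:

\begin{conjecture}\label{conj}
The big quantum cohomology of a Fano manifold $X$ is generically semisimple
if and only if $D^b(X)$ has a full exceptional collection. In this case
$S_{ij}=\chi(E_i,E_j)$ for a suitable such collection $(E_i)$.
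\end{conjecture}

\begin{definition}
A sequence $(E_i)$ in a triangulated category is an exceptional collection
if $\Ext^*(E_i,E_i)=\bC$ and $\Ext^*(E_i,E_j)=0$ for $i>j$. It is full if
it generates the category.
\end{definition}

Gamma conjecture II of Galkin, Golyshev and Iritani \cite{GGI} adds that
the basis above corresponds to the classes $\widehat\Gamma_X\ch(E_i)$ in
the integral structure of \cite{Ir1}. The statement on Stokes matrices is
known for projective spaces \cite{Gu}, Grassmannians \cite{Ue,GGI}, toric
Fano manifolds \cite{FZ}, quadrics \cite{HK} and del Pezzo surfaces
\cite{HKLS}, among others. For general flag varieties, full exceptional
collections were found only recently by Samokhin and van der Kallen
\cite{SK}; see \cite{LLYZ} for semisimplicity. In each case the collection
is built from the particular geometry of the variety. Our result is:

\begin{theorem}\label{th:main}
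Let $X$ be a complex Fano manifold on which an algebraic torus acts with
finitely many fixed points.
\begin{enumerate}
\item $D^b(X)$ has a full exceptional collection.
\item The big quantum cohomology of $X$ is generically semisimple.
\item If $c_1(X)\star$ has distinct eigenvalues at $h$, then for every
admissible direction the asymptotic basis of \eqref{eq:qde} corresponds, up
to signs, to $\widehat\Gamma_X\ch(E_i)$ for a full exceptional collection
$(E_i)$. In particular $S_{ij}=\chi(E_i,E_j)$.
\end{enumerate}
\end{theorem}

The main assertion is the first. The torus may be one-dimensional, and
nothing is assumed about its weights or orbits. Semisimplicity is meant in
the sense of formal power series. We do not treat the Stokes matrix when
the eigenvalues are distinct at no point of $H^2(X;\bC)$.

We may assume that the torus is $T=\bC^\times$. The proof follows the
proposal of Halpern-Leistner \cite{HL2} to lift quantum central charges to
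stability conditions, but applies it to $[X/\mu_d]$ for a large subgroup
$\mu_d\subset T$. The central charge then has an extra parameter $y$. For
large $y$ it lifts, because a sequence of flips gives $[X/\mu_d]$ a full
exceptional collection. We show that it lifts for all $y$ when the volume
of $X$ is large. This is a local question at the fixed points, and we
answer it by comparison with $(\bP^1)^n$. Hartogs' theorem then gives a
lift everywhere, and the monodromy around $y=0$ produces a collection which
descends to $X$.

Sections \ref{sec:hol}--\ref{sec:glue} contain general facts on stability
conditions. Sections \ref{sec:Z} and \ref{sec:win} study the central
charge, Sections \ref{sec:entire} and \ref{sec:wall} lift it, and Section
\ref{sec:proof} proves Theorem \ref{th:main}. Throughout, $K$ and $\delta$
denote large and small positive constants whose values may change.

\section{Holomorphic families of stability conditions}\label{sec:hol}

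Our categories have full exceptional collections, or are thick
subcategories of such. A stability condition $\sigma=(Z,\cP)$ \cite{Br} is
required to have the support property for the class $v(E)$ in the ambient
Grothendieck group. The mass $m(E)$ is subadditive in triangles \cite{Ik}.
For a linear function $U$ of $v(E)$, possibly vector-valued, put
\[
 \|U\|=\|U\|_\sigma=\sup_{E\ne0}\frac{|U(E)|}{m(E)}
 =\sup_{E\ \mathrm{semistable}}\frac{|U(E)|}{|Z(E)|}.
\]
We use Bridgeland's metric, the supremum of the changes of
$\phi^\pm(E)$ and $\log m(E)$, and the deformation theorem \cite{Br,Ba} in
the following form. A path $Z_t$ starting at $Z$ lifts uniquely as long as
$\int\|\dot Z_t\|_{\sigma_t}dt$ is finite, and this integral bounds the
distance. Any $Z'$ with $\|Z'-Z\|<1/2$ lifts at distance $O(\|Z'-Z\|)$. Two
stability conditions with the same central charge coincide if their
slicings are at distance less than one.

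\begin{lemma}\label{lem:max}
Let $\sigma_x$ and $U_x$ depend holomorphically on $x$ near a closed disc.
Let $\Phi$ be smooth and convex, let $g(x)$ be smooth, and let $F(x)$ be
the supremum of $\Phi(U_x(E)/Z_x(E))-g(x)$ over $\sigma_x$-semistable $E$.
Suppose that $\sup F$ exceeds the supremum on the boundary. Then there are
an interior point $x$ and a $\sigma_x$-stable object $E$ such that
$\Phi(U(E)/Z(E))-g$ is arbitrarily close to $\sup F$ at $x$ and has
non-positive Laplacian there.
\end{lemma}

\begin{proof}
Maximize $\Phi(U(E)/Z(E))-g-\eta\log|Z(E)|$ for small $\eta>0$. Only
finitely many classes have semistable objects of bounded mass. The locus
where a class has a semistable object is closed, since the
Harder-Narasimhan (HN) factors at a limit point have classes in a finite
set and phases tending to each other. So the maximum is attained, at an
interior point if $\eta$ is small. The ratio $U(E)/Z(E)$ is a convex
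combination of the ratios of the stable factors of $E$, which have smaller
mass. Hence $E$ is stable, and it remains so nearby.
\end{proof}

\begin{corollary}\label{cor:stein}
The function $\log\|U_x\|_{\sigma_x}$ is subharmonic. Every connected
component of the space of stability conditions is a Stein manifold.
\end{corollary}

\begin{proof}
Lemma \ref{lem:max} with $\Phi=|\cdot|^2$ and $g=-\eps|x|^2$ shows that
$\|e^{f}U\|$ obeys the maximum principle for every holomorphic $f$. This
gives the first claim. A component is a Riemann domain in which the ball of
radius $1/\|v\|_\sigma$ about $\sigma$ lifts. Since $\log\|v\|$ is
plurisubharmonic, the continuity principle for analytic discs holds. The
domain is therefore Stein by Oka's theorem \cite{DG}.
\end{proof}

A Stein manifold is a closed submanifold of an affine space. So Hartogs'
theorem applies to holomorphic lifts, and so does Bochner's theorem
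\cite{Ho}: a lift on a connected tube domain extends to its convex hull.

\begin{lemma}\label{lem:der}
Write $\partial=d/dx$.
\begin{enumerate}
\item[(a)] If a holomorphic family on $|x|\le r$ satisfies
$\|\partial^kZ\|\le\sum_{i<k}A^{k-i}\|\partial^iZ\|$, then
$\|\partial^iZ\|\le K(A+1/r)^i$ at $x=0$ for $i\le k$, with $K$ depending
only on $k$.
\item[(b)] Let $P$ be a monic polynomial of degree $k$. Take a sequence of
families on discs whose radii tend to infinity, with
$\|P(\partial)Z\|\le o(1)\sum_{i<k}\|\partial^iZ\|$ uniformly. Then the
vectors $\psi=(\partial^iZ(E)/Z(E))_{i<k}$ of semistable objects at $x=0$
accumulate in the convex hull of the vectors $(\lambda^i)_{i<k}$ with
$P(\lambda)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first prove (b) when the $\|\partial^iZ\|$ are bounded. If it fails,
choose a real linear function $l$ and $\eps>0$ such that
$\Phi=l+\eps|\cdot|^2$ is larger at an accumulation point than at all the
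vectors $(\lambda^i)$. Apply Lemma \ref{lem:max} with $g=|x|^2/r$, where
$r$ is the radius. We get stable objects with the same strict inequality
and with
\[
 \Delta\Phi(\psi)=4\eps\sum_{i<k}|\psi_{i+1}-\psi_1\psi_i|^2\le4/r .
\]
Any limit of their vectors has $\psi_i=\psi_1^i$ and $P(\psi_1)=0$, a
contradiction.

For (a), put $M=\max_{0<i<k}\|\partial^iZ\|^{1/i}$ and suppose that
$M(0)/(A+1/r)\to\infty$ along a sequence. Move the origin to a maximum of
$(r-|x|)M(x)$ and rescale so that $M=1$ there, as in Zalcman's lemma. Then
$M\le2$ on growing discs and $\|\partial^kZ\|\to0$. This contradicts the
case just proved, with $P=\partial^k$. Finally, (a) supplies the
boundedness assumed in (b).
\end{proof}

\section{Increasing the volume}\label{sec:flow}

Let $Y$ be a smooth Deligne-Mumford stack, and consider a category of
complexes on $Y$ with prescribed proper support. We call a line bundle
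\emph{small} for $\sigma$ if tensoring with it changes all $\phi^\pm(E)$ by
at most a small constant $\delta$. Only boundedly many powers of a line
bundle will be used at a time, and $\delta$ is chosen accordingly. For a
section $s$ of $H$, let $C_s$ be the cone of $s\colon\cO\to H$. Part (a)
below is the Bayer property used by Li \cite{Li}.

\begin{lemma}\label{lem:bayer}
Let $H$ be globally generated.
\begin{enumerate}
\item[(a)] If $\cP(\ge\phi)\otimes H^{-1}\subset\cP(\ge\phi-1)$ for all
$\phi$, then $\cP(\ge\phi)\otimes H\subset\cP(\ge\phi)$.
\item[(b)] If $H$ is small, then $\cP(>c)\otimes C_s\subset\cP(>c)$ and
$\cP(\le c)\otimes C_s\subset\cP(\le c+1)$. Moreover, each of the
conditions ``$s$ is invertible on $E$'' and ``$s$ is zero on $E$'' passes
to the HN truncations of $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
A Koszul complex writes $H$ as an iterated extension of copies of
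$H^{-k}[k]$ with $k\ge0$. This gives (a) and the inclusions in (b). Let
$A\to E\to B$ be the truncation at $c$. If $E\otimes C_s=0$, then
$A\otimes C_s\cong B\otimes C_s[-1]$ lies in $\cP(>c)\cap\cP(\le c)=0$. If
$s$ is zero on $E$, then $s\colon A\to A\otimes H$ factors through
$B\otimes H[-1]\in\cP(\le c)$, so it is zero. The argument for $B$ is dual.
\end{proof}

In particular, if the pull-back of a very ample bundle by $Y\to\bar Y$ is
small, then $\sigma$ restricts to the objects supported on any one fiber.

\begin{lemma}\label{lem:flow}
Let $H^e$ be globally generated. Let $Z_\omega$ be a polynomial of degree
at most $n$ in $\omega$, with $Z_{\omega+2\pi i}(E)=Z_\omega(E\otimes H)$.
Suppose that it has a lift with the same periodicity on $\Re\omega=0$, and
that $\|\partial^kZ\|\le\eps^k$ there, with $\eps$ small in terms of $n$
and $e$. Then the lift extends to $\Re\omega\ge0$, and
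\[
 \|\partial^kZ_\omega\|\le K(\eps^{-1}+\Re\omega)^{-k},\qquad
 m_\omega\ge\tfrac12m_{i\Im\omega}.
\]
\end{lemma}

\begin{proof}
Put $l=\eps^{-1}+\Re\omega$. Suppose that the lift exists on a strip, and
that $m_{\omega'}\le4m_\omega$ there whenever $\omega-\omega'\ge0$. Then
$|Z_{\omega'}(E)|\le12\,m_\omega(E)$ on the horizontal segment of length
$l$ ending at $\omega$; for $\Re\omega'<0$ use Taylor's formula. Markov's
inequality for polynomials gives the bound on $\partial^kZ$. Hence $H^e$ is
small. For semistable $E$ put $\psi=\partial Z(E)/Z(E)$. By Lemma
\ref{lem:bayer}(a),
\[
 0\le\Im\frac{Z(E\otimes H^e)}{Z(E)}=2\pi e\Re\psi+O(l^{-2}).
\]
So $\log m$ decreases by at most $\int Kl^{-2}dl\le K\eps$ along a
horizontal line. This improves the factor $4$ to $2$. Since
$\|\partial Z\|$ is bounded, the strip can be enlarged indefinitely.
\end{proof}

\section{Gluing}\label{sec:glue}

A stability condition is \emph{split} along a semiorthogonal decomposition
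$\langle\cA_1,\dots,\cA_M\rangle$ if each $\cP(\phi)$ is the direct sum of
its intersections with the $\cA_i$. It is \emph{tame} if it lies at finite
distance from one split along a full exceptional collection. For a tame
stability condition, $E$ is built from at most $Km(E)$ shifts of finitely
many fixed objects. Hence an exact functor out of the category changes
masses by a bounded factor and phases by a bounded amount, and
\begin{equation}\label{eq:masshom}
 \dim\Ext^*(F,E)\le K_F\,m(E),
\end{equation}
which is the mass-Hom bound of \cite{HLR}. Tame stability conditions on the
$\cA_i$, multiplied by $e^{u_i}$, therefore give a split one when
$\Im u_1\ll\dots\ll\Im u_M$; compare \cite{CP}. We need to allow gaps in
mass instead of phase. The next lemma is close to the deformation of lax
stability conditions in \cite{BPPW}.

Let $\cN\subset\cD$ be admissible, with left and right adjoints $i^*$ and
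$i^!$ to the inclusion. The cone of $i^!E\to i^*E$ depends only on the
image $\bar E$ in $\cD/\cN$; call it $C(\bar E)$. Given tame $\sigma'$ on
$\cN$ and $\sigma''$ on $\cD/\cN$, put
\begin{align*}
 \cQ(\ge\phi)&=\{E\mid i^*E\in\cP'(\ge\phi),\ \bar E\in\cP''(\ge\phi)\},\\
 \cQ(\le\phi)&=\{E\mid i^!E\in\cP'(\le\phi),\ \bar E\in\cP''(\le\phi)\},
\end{align*}
and similarly with strict inequalities. These define t-structures
\cite{BBD}. They form a slicing $\cQ$, since truncating $E$ at the finitely
many phases of $\bar E$ leaves objects of $\cN$ in between.

\begin{lemma}\label{lem:two}
Suppose that $m'(C(F))\le\eta\,m''(F)$ for all $F$, with $\eta$ small. Then
$Z(E)=Z'(i^*E)+Z''(\bar E)$ is the central charge of a tame stability
condition whose slicing is within $O(\eta)$ of $\cQ$. Its mass is within an
absolute factor of $\mu(E)=m'(i^*E)+m''(\bar E)$.
\end{lemma}

\begin{proof}
Let $E\in\cQ(\phi)$ and rotate so that $\phi=0$. Put $A=i^*E$ and
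$C=C(\bar E)$. For $\theta\ge0$, the cohomology of $A$ in the heart
$\cP'(\theta,\theta+1]$ injects into that of $C$. Apply
$\Im e^{-i\pi\theta}Z'$. Integrating over $\theta\ge0$ gives
$m'(A)-\Re Z'(A)\le2m'(C)$, and summing over integers $\theta\ge0$ gives
$|\Im Z'(A)|\le m'(C)$. Thus
\begin{equation}\label{eq:almost}
 |Z(E)-e^{i\pi\phi}\mu(E)|\le3\eta\,\mu(E).
\end{equation}

If we raise all phases of $\sigma''$ far enough, $(Z,\cQ)$ is a split
stability condition. Lower them back continuously and lift the path.
Suppose that the lift $\cP$ is within $1/4$ of $\cQ$, and let
$E\in\cP(\phi)$. The part of $E$ in $\cQ(>\phi+2\eta)$ lies in
$\cP(\phi-1/4,\phi]$, so it vanishes by \eqref{eq:almost}. The same holds
from below. Hence $\cP$ stays within $2\eta$ of $\cQ$, and $m\ge\mu/2$ by
\eqref{eq:almost}. This bounds $\|\dot Z\|$, so the whole path lifts.

It remains to bound $m$ from above. Every $F\in\cP''(\phi)$ has a lift in
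$\cQ(\phi)$ whose $i^*$ is the part of $C(F)$ of phase $>\phi+1$. Any $E$
is built from such lifts of the HN factors of $\bar E$ and objects of $\cN$
of total mass at most $2\mu(E)$.
\end{proof}

Let $u_1,\dots,u_M\in\bC$ be distinct. A \emph{system of paths} consists of
disjoint paths from the $u_i$ to $-\infty$, ordered from bottom to top.
Attach a semiorthogonal decomposition to one system. The action of the
braid group by mutations then attaches one to every system, also after a
motion of the points. We call this \emph{transport}, and call the component
$\cA_i$ the \emph{block} at $u_i$. Mutation functors identify the blocks at
$u_i$ for different systems. A system is \emph{steep} if the path from
$u_i$ lies in the sector $|\arg(u_i-u)|\le\pi/2-\delta$.

\begin{proposition}\label{prop:glue}
Fix $\delta$, finitely many decompositions related by transport, and tame
stability conditions $\sigma_i^0$ on the blocks. Let $\eps$ be small. Let
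$Z$, $u_i$ and $\sigma_i=(Z_i,\cP_i)$ vary continuously, and suppose that at
each parameter there is $R\ge1/\eps$ such that
\begin{enumerate}
\item[(i)] $|u_i-u_j|\ge R$ and $\dist(\sigma_i,\sigma_i^0)\le\eps R$;
\item[(ii)] $\|e^{-u_i}Z-Z_i\|_{\sigma_i}\le\eps$ on the blocks of some
steep system.
\end{enumerate}
Suppose that this system and the horizontal ones give decompositions from
the fixed list. Then $Z$ has a canonical continuous lift $\sigma$, which we
call \emph{glued}. It lies within $O(R+\max|u_i|)$ of a fixed tame
stability condition. It is split along the horizontal system when the
$\Im u_i$ differ by at least $\sqrt\eps R$. For every $U$, and any steep
system in the list,
\begin{equation}\label{eq:norm}
 K^{-1}\|U\|_\sigma\le\max_i\|e^{-u_i}U|_{\cA_i}\|_{\sigma_i}
 \le K\|U\|_\sigma .
\end{equation}
\end{proposition}

\begin{proof}
The blocks at $u_i$ for two steep systems agree modulo blocks located in
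the sector at $u_i$. These have $\Re u_j\le\Re u_i-R\sin\delta$, while the
functors involved change $\sigma_i$-masses by at most $Ke^{2\eps R}$. So
the difference is negligible, and we may use the horizontal system.

Order the blocks by $\Re u_i$ and cut the list into groups at the gaps
larger than $R/4M$. The groups are the successive quotients of an
admissible filtration. Within a group the $\Im u_i$ differ by at least
$R/2$, so the $e^{u_i}\sigma_i$ give a split stability condition. Apply
Lemma \ref{lem:two} repeatedly, starting from the lightest group; the gaps
make $\eta$ exponentially small in $R$. The resulting mass is comparable to
$\sum|e^{u_i}|m_i(E_i)$, where $E_i$ are the components of $E$. By (ii) the
resulting central charge is within $O(\eps)$ of $Z$, and we deform it to
$Z$. This gives $\sigma$ and the estimates.

The slicing of $\sigma$ is close to the one obtained by iterating the
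construction of $\cQ$ over all blocks. For two blocks with a large phase
gap that construction gives the split slicing, whichever block is taken as
the subcategory. So this slicing is independent of the grouping and of
ties, varies continuously, and is split when all phase gaps are large. The
remaining claims follow from uniqueness of nearby lifts.
\end{proof}

In our applications the imaginary parts of the parameters can be kept
bounded by periodicity. The list of decompositions is then finite.

\section{Central charge from equivariant quantum cohomology}\label{sec:Z}

Let $n=\dim X$. At a fixed point $p$, let $w_{p,1},\dots,w_{p,n}$ be the
tangent weights, and put
\[
 c_p=\sum_iw_{p,i},\qquad\Gamma_p(\lambda)=\prod_i\Gamma(w_{p,i}\lambda).
\]
Let $N$ be the character of weight one and $\lambda$ its Chern class. The
anticanonical bundle $L$ has weight $c_p$ at $p$. Fix $h$ and an
equivariant lift with $h|_p=h_p\lambda$. We give a class $\beta$ the weight
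$q^{c_1\cdot\beta}e^{-h\cdot\beta}$, where $q=e^{-\tau}$. Let $J$ be the
fundamental solution of \cite[Section 2]{Ir2} at $z=-1$. It acts on
localized equivariant cohomology and satisfies
\begin{equation}\label{eq:J}
 \partial_\tau\bigl(e^{\tau c_1}J\alpha\bigr)=e^{\tau c_1}J(c_1\star\alpha),
 \qquad J=1+O(q).
\end{equation}
Let $M$ be a common multiple of the weights and of the nonzero differences
$c_p-c_{p'}$.

\begin{lemma}\label{lem:J}
The series $J$, written in the fixed-point basis, converges uniformly for
bounded $q$ and $\dist(\lambda,\frac1M\bZ)\ge\delta$. If moreover
$|\lambda|\ge|q|$, then
\[
 |J|\le Ke^{K|q|},\qquad
 J=\operatorname{diag}(e^{a_pq})+O(e^{K|q|}/|\lambda|)
\]
for some constants $a_p$.
\end{lemma}

\begin{proof}
Since $X$ is Fano,
$c_1\star=\lambda\operatorname{diag}(c_p)+\sum_{i\ge1}q^i\lambda^{1-i}A_i$,
a finite sum with constant $A_i$. For $J=\sum q^kJ_k$, equation
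\eqref{eq:J} reads
\[
 \bigl((c_p-c_{p'})\lambda-k\bigr)(J_k)_{pp'}
 =\sum_i\lambda^{1-i}(J_{k-i}A_i)_{pp'} .
\]
Iterate this. In a term with $l$ steps, all denominators are at least
$\delta$, and at most $K(1+t)$ of them are at most $t$. Their product is
thus at least $l!/K^l$. If $|\lambda|\ge|q|$, each numerator is at most
$K|q|$. This gives convergence and the first bound. An invariant curve of
degree one is irreducible, so $A_1$ does not join different points with the
same $c_p$. The terms using only $(A_1)_{pp}$ sum to an exponential. Any
other term has a factor $q/\lambda$, or a denominator at least
$|\lambda|/2$, or at least $|\lambda|/K$ steps.
\end{proof}

For $E\in K_T(X)$, let $\ch_p(E)$ be the character of $E|_p$ at
$e^{2\pi i\lambda}$. For $\alpha\in H_T^*(X)$ put
\[
 f^\alpha(E)(\lambda)=\sum_pe^{(c_p\tau+h_p)\lambda}\,
 \Gamma_p(\lambda)\ch_p(E)\,(J\alpha)|_p .
\]
At $\lambda=0$ these are, up to normalization, the components of the
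solution of \eqref{eq:qde} attached to $\widehat\Gamma_X\ch(E)$, with
$z=1/q$. The next statement is analogous to the cancellation of poles in
\cite{AO}.

\begin{proposition}\label{prop:entire}
The function $f^\alpha(E)$ is entire in $\lambda$. Moreover
$f^\alpha(\lambda-1)=f^{\mathbb S\alpha}(\lambda)$, where $\mathbb S$
preserves $H_T^*(X)[q^{\pm1}]$ and its part of top degree is quantum
multiplication by an invertible element $\Sigma$ of degree zero.
\end{proposition}

\begin{proof}
The second claim is the intertwining property of the shift operator
\cite[Section 3]{Ir2}, and $\Sigma$ is the Seidel element. For the first,
we run the localization argument given there with a fractional cocharacter
$\nu=k/M$. Put $g=e^{2\pi i\nu}\in T$. There is an $X$-bundle over
$\bP(1,M)$ with fiber $X$ over $0$ and $[X/\mu_M]$ over $\infty$, in which
the section through $p$ has normal line bundles of degrees $-\nu w_{p,i}$.
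Rotate the base with weight $-1$ at $0$. Then the equivariant parameter is
$\lambda$ over $0$ and $\lambda-\nu$ over $\infty$.

Consider twisted stable maps in section classes, with an ordinary marking
over $0$ and a marking in the sector $X^g$ over $\infty$. Their moduli
spaces are proper. Inserting $\alpha$ at the first marking and pushing
forward by the second gives a series in $q$ with coefficients in
$H_T^*(X^g)$. A fixed map consists of the section through some $p$ and
trees in the two fibers. The trees over $0$ contribute $(J\alpha)|_p$. The
section contributes its weight $e^{(c_p\tau+h_p)\nu}$ and the inverse Euler
class of the cohomology of its normal bundle, which is
\[
 \prod_i\frac{\Gamma(w_{p,i}\lambda)}
 {\Gamma\bigl(1-\{-\nu w_{p,i}\}+w_{p,i}(\lambda-\nu)\bigr)} .
\]
The trees over $\infty$ contribute the adjoint of the fundamental solution
of $[X/\mu_M]$ on the sector $X^g$. This operator is $1+O(q)$, and its
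coefficients are holomorphic at $\lambda=\nu$. The denominators above are
the restrictions of an invertible characteristic class on $X^g$, also
holomorphic at $\nu$. Hence there is a class on $X^g$, holomorphic at
$\nu$ coefficientwise in $q$, whose restrictions are
\[
 e(T_pX^g)\,e^{(c_p\tau+h_p)\nu}\,\Gamma_p(\lambda)\,(J\alpha)|_p .
\]
The functions $e^{(c_p\tau+h_p)(\lambda-\nu)}\ch_p(E)$ are also the
restrictions of a holomorphic class on $X^g$. So $f^\alpha(E)$ is an
integral over $X^g$, and its coefficients have no pole at $\nu$. By Lemma
\ref{lem:J} the series converges uniformly on a circle around $\nu$.
\end{proof}

Fix a large prime $d$. Put $y=e^{-b/d}$ and
\begin{equation}\label{eq:Z}
 Z^\alpha(E)=\frac1{2\pi i}\int\Gamma(d\lambda)e^{b\lambda}f^\alpha(E)\,d\lambda
 =\frac1d\sum_{k\ge0}\frac{(-y)^k}{k!}f^\alpha(E)(-k/d),
\end{equation}
where the contour encircles $(-\infty,0]$. This is a Fourier transform of
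the kind studied in \cite{Ir3}. It depends only on the class of $E$ on
$[X/\mu_d]$. Our central charge is $Z=Z^1$. It is \emph{periodic}: adding
$2\pi i$ to $b$ or to $\tau$ has the same effect as tensoring $E$ with $N$
or with $L$. We use the same word for lifts.

Let $\vZ$ be the vector of the $Z^{\lambda^i\alpha}$, where $0\le i<d$ and
$\alpha$ runs over a homogeneous basis of $H_T^*(X)$ over $\bC[\lambda]$.
Give $y$, $q$ and $\lambda$ degree one.

\begin{lemma}\label{lem:ode}
\begin{enumerate}
\item[(a)] $\vZ$ satisfies a linear system in $b$ and $\tau$ with
coefficients in $\bC[y^d,q^{\pm1}]$. The parts of top degree are
multiplication by $\lambda$ and $c_1$ on the quotient of equivariant
quantum cohomology by
\begin{equation}\label{eq:spec}
 (d\lambda)^d=y^d\Sigma .
\end{equation}
\item[(b)] For any constant vector field $\partial$ in $(b,\tau,h)$ there is
an equation $\partial^kZ=\sum_{i<k}a_i\partial^iZ$, where
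$a_i\in\bC[y^d,q^{\pm1},e^{\pm h}]$ has degree at most $k-i$.
\item[(c)] The matrix of $\vZ$ on a basis of $K([X/\mu_d])$ has determinant
$\exp O(1+|b|+|\tau|+|q|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\partial_bZ^\alpha=Z^{\lambda\alpha}$ and
$\partial_\tau Z^\alpha=Z^{c_1\star\alpha}$. Shifting $\lambda$ by one in
\eqref{eq:Z} gives
$Z^{d\lambda(d\lambda+1)\cdots(d\lambda+d-1)\alpha}=y^dZ^{\mathbb S\alpha}$.
For large $d$ this lowers the degree in $\lambda$, which proves (a). For
(b), homogenize the system. The derivatives of $Z$ span a graded submodule
of a finite module over a Noetherian ring.

For large $d$, monomials of degree at most one involving $y$ do not occur
in the system. So its traces are polynomials of degree at most one in $q$,
and (c) follows from Liouville's formula if the determinant is nonzero. If
$\vZ(E)=0$, then all $f^\alpha(E)(-k/d)$ vanish. For $k=0$ this says that
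the non-equivariant class of $E$ is zero. For $0<k<d$ it says that all
$\ch_p(E)$ vanish at $-k/d$. Hence $E=0$ in $K([X/\mu_d])\otimes\bC$.
\end{proof}

\section{Derived categories of the quotients}\label{sec:win}

Let $T$ act on $X\times\bC$, with weight $w_{p,0}=d$ on the second factor.
Let $\eta_p^+$ and $-\eta_p^-$ be the sums of the positive and of the
negative numbers among $w_{p,0},\dots,w_{p,n}$, and put
$D=D_p=\eta_p^+-\eta_p^-=d+c_p$. Let $\gamma_1>\dots>\gamma_\ell$ be the
values of $c_p$. We say that $p$ has \emph{level} $j$ if $c_p=\gamma_j$,
and put
\[
 s_j=b+\gamma_j\tau,\qquad s_p=s_j+h_p,\qquad
 r_j=e^{-\Re s_j/(d+\gamma_j)},\qquad H_j=L\otimes N^{-\gamma_j}.
\]
Let $Y_j$ be the quotient stack of the semistable locus for the
linearizations $bN+\tau L$ with $s_j>0>s_{j+1}$. Then $Y_0$ is empty and
$Y_\ell=[X/\mu_d]$. Conditions involving a missing index are omitted.

The stacks $Y_j$ and $Y_{j-1}$ are related by a flip over a projective
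variety $\bar Y_j$, polarized by a power of $H_j$. Over each point $p$ of
level $j$ the fibers are the weighted projective stacks $P_p^+$ and $P_p^-$
of the positive and negative weights. By Luna's slice theorem, the flip
near them is the linear one given by $w_{p,0},\dots,w_{p,n}$. A coordinate
of weight $w$ is a section of $N^w$. We write $\cD_p\subset D^b(Y_j)$ for
the objects supported on $P_p^+$. This category depends only on the
weights. Put $E_{p,k}=\cO_{P_p^+}\otimes N^k$.

We use the theory of windows \cite{HL1,BFK}. An object of $D^b(Y_j)$ has a
unique equivariant lift to $X\times\bC$ whose weights at each $p$ lie in a
prescribed interval, of $\eta_p^+$ integers if $p$ has level at most $j$,
and of $\eta_p^-$ integers otherwise. Restricting such lifts embeds
$D^b(Y_{j-1})$ in $D^b(Y_j)$. If $\cW_k$ is the image for the interval
starting at $k$, then
\begin{equation}\label{eq:window}
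\begin{gathered}
 D^b(Y_j)=\langle E_{p,k-a},\dots,E_{p,k-1},\cW_k,
 E_{p,k},\dots,E_{p,k-a+D-1}\rangle,\\
 \langle\cW_k,E_{p,k}\rangle=\langle E_{p,k},\cW_{k+1}\rangle .
\end{gathered}
\end{equation}
Here we have displayed one point of level $j$. Different points contribute
mutually orthogonal objects, and their windows are chosen independently.

Define
\[
 \log\lambda_{p,k}=-\frac1D\Bigl(s_p+2\pi i\bigl(k+\tfrac12\eta_p^-\bigr)
 +\sum_{i=0}^nw_{p,i}\log|w_{p,i}|\Bigr),
\]
and $u_{p,k}=-D\lambda_{p,k}-\frac n2\log r_j$. The $D$ points $u_{p,k}$
with $-\pi<\arg\lambda_{p,k}\le\pi$ form the \emph{ring} of $p$. Suppose
that $1\ll r_{j+1}\ll\dots\ll r_\ell$. We place $D^b(Y_j)$ at the origin,
and $E_{p,k}$ at $u_{p,k}$ for $p$ of level greater than $j$. Objects at
the same point form one block. The path from $u_{p,k}$ follows the outside
of its ring to the leftmost point. Paths from inside cross each ring
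through its leftmost gap. This system is steep. We attach to it the nested
decompositions \eqref{eq:window}, with $k$ the first index such that
$\arg\lambda_{p,k}<0$. The weights $i$ in this window satisfy
\begin{equation}\label{eq:centered}
 |\Im s_p+2\pi i|\le\pi(\eta_p^-+1).
\end{equation}
We call the result the \emph{window decomposition}.

As the parameters move, window decompositions are related by transport.
When $\arg\lambda_{p,k}$ crosses $0$, this is the second line of
\eqref{eq:window}. When it crosses $\pm\pi$, the object is mutated through
the rest of $D^b(Y_j)$, where $j$ is the level of $p$. This mutation is the
Serre functor, which sends $E_{p,k+D}$ to $E_{p,k}[n]$.

\begin{lemma}\label{lem:asym}
Let $\Im b$ and $\Im\tau$ be bounded, and embed all categories by the
windows just described.
\begin{enumerate}
\item[(a)] Let $p$ have level $j$, let $|\arg\lambda_{p,k}|\le\pi$, and let
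$r_j/(1+|q|)$ and all $r_i/r_j$ with $i>j$ be large. Then
$|\vZ(E_{p,k})|\le r_j^Ke^{K|q|}|e^{u_{p,k}}|$, and as $r_j\to\infty$
\[
 Z(E_{p,k})=A_p\lambda_{p,k}^{-n/2}e^{-D\lambda_{p,k}+a_pq}
 \bigl(1+o(1)+O(e^{K|q|}/r_j)\bigr),\qquad A_p\ne0 .
\]
\item[(b)] There are periodic central charges $V_j$ and $W_j$ on $Y_j$,
with
\[
 V_j(E)=\int_{Y_j}\widehat\Gamma_{Y_j}e^{bN+\tau L+h}\ch(E),
\]
such that for large $\Re\tau$, $\Re s_{j+1}\le0$ and
$r_j\le K\sqrt{\Re\tau}$,
\[
 |Z-W_j|\le K(e^{-\delta\Re\tau}+e^{\delta\Re s_{j+1}})|v|
 \quad\text{on }K(Y_j).
\]
The difference $W_j-V_j$ is a combination of functions $\chi(F,-)$ with
$F\in\cD_p$ and $p$ of level $j$. Its coefficients depend only on $s_j$ and
decay exponentially as $\Re s_j\to+\infty$.
\item[(c)] As $\Re s_j\to-\infty$, the formula in (a) holds for $W_j$ with
$q=0$, and $W_j-V_{j-1}=O(e^{\delta\Re s_j})$ on $K(Y_{j-1})$.
\item[(d)] Let $s_j$ range over a fixed disc and $\Re\tau\to\infty$. For
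any $K'$ there is a finite-dimensional space of entire functions of $s_j$,
independent of $\tau$, which contains $Z(E)$ for all $E\in K(Y_j)$ up to an
error $O(e^{-K'\Re\tau})|v(E)|$.
\end{enumerate}
\end{lemma}

Here $\ch$ is normalized by $\ch(N)=e^{2\pi iN}$.

\begin{proof}
By Proposition \ref{prop:entire}, the contour in \eqref{eq:Z} may cross the
real axis at any $\rho>0$. Choose $\rho$ away from $\frac1M\bZ$ and split
the integrand into its terms at the fixed points. The contour of each term
can then be moved freely off the real axis. If the weights at $p'$ satisfy
\eqref{eq:centered}, we may take the line $\Re\lambda=\rho$, since $d$ is
large.

(a) Use a lift of $E_{p,k}$ which vanishes at the other points of level at
most $j$ and has
$\ch_p=e^{2\pi ik\lambda}\prod_{w<0}(1-e^{-2\pi iw\lambda})$. Up to a
constant, the term at $p$ is the integral of
\[
 e^{(s_p+2\pi i(k+\eta_p^-/2))\lambda}\,
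 \frac{\prod_{w>0}\Gamma(w\lambda)}{\prod_{w<0}\Gamma(1-w\lambda)}\,
 (J\alpha)|_p .
\]
By Stirling's formula, the factor in front of $J\alpha$ is asymptotic to a
constant times
$\lambda^{-(n+1)/2}\exp D(\lambda\log(\lambda/\lambda_{p,k})-\lambda)$. Take
a contour through $\rho\approx|\lambda_{p,k}|$ on which this exponential is
largest at the saddle $\lambda_{p,k}$. For $|\arg\lambda_{p,k}|<\pi/2$ it
follows the right half of the circle through the saddle. For larger
arguments it follows the real axis to $|\lambda|=\delta r_j$, and then the
ray through the saddle. Near the saddle it is a steepest descent arc, and
it stays at distance $r_j^{1/4}$ from the negative axis. The saddle-point
method and Lemma \ref{lem:J} give both estimates for this term. A term of
level $i>j$, taken on the vertical line, is
$O(\exp\rho(K-\log(r_i/\rho)))$, which is negligible.

(b), (c) Take $\rho$ small and fixed. A term of level $i>j$ is
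$O(e^{\rho\Re s_i})$. In the other terms we replace $J$ by $1$, at a cost
$O(e^{-\Re\tau/2+Kr_j})$. Their residues at $\lambda=0$ add up to $V_j$ by
Kalkman's formula \cite{Ka}. Define $W_j$ by adding the residues at
$\lambda<0$ of the terms of level $j$. These depend only on the restriction
of $E$ to the $P_p^+$, so they have the stated form. The remaining residues
are $O(e^{-\delta\Re\tau})$. For $j=\ell$ and $\Re s_\ell\ge\Re\tau$, use
the series in \eqref{eq:Z} instead. Finally, $W_j-V_{j-1}$ is the sum of
the terms of level $j$ with $J=1$, which gives (c).

(d) Keep finitely many coefficients of $J$, and move the contours of the
terms of level different from $j$ across finitely many poles. The residues
are exponential polynomials in $s_j$, and each coefficient of a term of
level $j$ is a fixed entire function.
\end{proof}

Choose integers $\nu_p$. Give $E_{p,k}$ the phase obtained from the
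logarithm of the formula in (a), increased by $2\nu_p$. The factor
$\lambda_{p,k}^{-n/2}$ makes the phase of $E_{p,k+D}$ exceed that of
$E_{p,k}$ by $n$, in agreement with the Serre functor. So Proposition
\ref{prop:glue}, with all levels in rings, gives a periodic lift of $Z$
wherever $Ke^{K|q|}\le r_1\ll\dots\ll r_\ell$. We call it the
\emph{standard lift}. For each $\tau$ it is defined for all large $|y|$.

The objects $E_{p,k}$ can be recognized as follows:

\begin{lemma}\label{lem:lef}
If $E\in\cD_p$ and $E,E\otimes N,\dots,E\otimes N^{D-1}$ is an exceptional
collection, then $E$ is a shift of some $E_{p,k}$.
\end{lemma}

\begin{proof}
We work on the total space of $\bigoplus_{w<0}N^w$ over $P=P_p^+$, with
zero section $i$ and projection $\pi$. The fiber coordinates are zero on
$E$ by semiorthogonality, so $E$ is a summand of $i_*i^*E$. Since $\pi_*$
is conservative and $\pi_*i_*=\mathrm{id}$, the functor $i_*$ preserves
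indecomposability. Hence $E=i_*F$. Now $\Ext^*(E\otimes N^k,E)$ is a direct
sum of shifts of $\Ext^*(F\otimes N^{k+a},F)$, where $a$ runs over the
partial sums of the $|w|$ with $w<0$. So $F$ is exceptional and
$\Ext^*(F\otimes N^k,F)=0$ for $0<k<\eta_p^+$. The Koszul complex of a
coordinate point of $P$ shows that the derived fiber of $F$ there has only
scalar invariant endomorphisms, so it is one-dimensional. As $F$ is rigid,
it is invariant under the torus of $P$. By semicontinuity all its derived
fibers are one-dimensional, and $F$ is a shifted line bundle.
\end{proof}

\section{Entire lifts}\label{sec:entire}

In this section we consider a periodic lift $\sigma$ of $Z$ defined for all
$\xi=(b,\tau)\in\bC^2$. For $\zeta>0$, let $\xi_\zeta$ be the point with
$(y,q)$ multiplied by $\zeta$. By an \emph{eigenvalue} at $\xi$ we mean an
eigenvalue of $-(d\lambda+c_1)$ on the algebra \eqref{eq:spec}. Eigenvalues
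are homogeneous of degree one. Their number is constant outside finitely
many values of $y/q$; call these points \emph{regular}. A regular point is
\emph{generic} if distinct eigenvalues have distinct real parts and
distinct imaginary parts. When $|y/q|$ is large, \eqref{eq:spec} becomes
$\lambda^D=\lambda_{p,k}^D(1+O(q/\lambda))$ on the branch of $p$. So the
eigenvalues are then
\begin{equation}\label{eq:eig}
 -D\lambda_{p,k}+O(|q|).
\end{equation}

We say that $\sigma$ is \emph{$\eps$-good} at $\xi$ if there are points
$u_i$ such that, for all large $\zeta$, $\sigma(\xi_\zeta)$ is glued with
constant $\eps$ from blocks at $\zeta u_i$, each generated by mutually
orthogonal exceptional objects. It is \emph{good} if this holds for every
$\eps$, with the $u_i$ eigenvalues.

\begin{lemma}\label{lem:good}
If $\sigma$ is $\eps$-good at some point, with $\eps$ small, then it is
good at every generic point. The decompositions are related by transport
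along paths of regular points.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:ode}(b) and \ref{lem:der}(a), the derivatives of $Z$ at
$\xi_\zeta$ have norm $O(\zeta)$, locally uniformly in $\xi$. By
\eqref{eq:norm}, the function $\zeta^{-1}\log Z(E)(\xi_\zeta)$ has bounded
derivatives for each exceptional generator $E$ of a block, as long as
$\sigma$ is glued. So $\sigma$ remains glued on a neighborhood of the given
point which does not depend on $\zeta$, and these functions form a normal
family there. By Lemma \ref{lem:ode}(a) and the Hukuhara-Turrittin theorem
\cite{Wa}, $Z(E)$ grows on generic rays like $e^{\zeta u+o(\zeta)}$ for an
eigenvalue $u$. Hence the functions converge to eigenvalues. Subdividing
the blocks according to the limits, we see that $\sigma$ is good at the
nearby generic points. Along a compact path of regular points, this step
can be repeated with a uniform size.
\end{proof}

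\begin{lemma}\label{lem:path}
Suppose that
\begin{equation}\label{eq:bound}
 \|\vZ\|\le K(1+|y|)^Ke^{K|q|}\qquad\text{for }|q|\ge1 .
\end{equation}
Let $\xi$ be generic, with $|y/q|$ large and no $\lambda_{p,k}$ real. If
$\sigma$ extends a standard lift, then it is $\eps$-good at $\xi$.
Conversely, suppose that it is good at $\xi$ with the window decomposition,
each $E_{p,k}$ lying at an eigenvalue \eqref{eq:eig} with the same indices.
Then it extends a standard lift.
\end{lemma}

\begin{proof}
Start from $\xi_\zeta$ with $\zeta$ large. Keep $b$ and $\Im\tau$ fixed,
and decrease $|q|$ to $1$, where the standard lifts are defined. Lemma
\ref{lem:asym}(a) applies near this segment. The $\lambda_{p,k}$ in a ring
sum to zero. So Lemma \ref{lem:ode}(c) and Hadamard's inequality turn the
upper bounds for the columns $\vZ(E_{p,k})$ into lower bounds. As long as
$\sigma$ is glued from the window decomposition, \eqref{eq:norm} and
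\eqref{eq:bound} then give
\[
 \bigl|\log|Z(E_{p,k})e^{D\lambda_{p,k}}|\bigr|\le K(|q|+\log|y|).
\]
The upper bound holds on discs of fixed radius in $\tau$. By Jensen's
formula, the argument varies by $O(|q|+\log|y|)$ on each unit interval, and
so by $O(\max|q|+\log^2|y|)$ in total. This is much smaller than $r_1$
along the segment. Hence hypothesis (i) of Proposition \ref{prop:glue}
persists from either end to the other, and (ii) holds if we define the
$Z_i$ by $Z$ itself. At $|q|=1$, Lemma \ref{lem:asym}(a) determines the
phases up to even integers. By periodicity these depend only on $p$.
\end{proof}

\begin{proposition}\label{prop:lines}
Let $X=(\bP^1)^n$, with $T$ acting with nonzero weights $w_1,\dots,w_n$.
For a suitable $h$ there is a periodic lift on $\bC^2$ which extends a
standard lift and satisfies $\|\vZ\|\le K(|y|+|q|+|q|^{-1})^K$.
\end{proposition}

\begin{proof}
We first let $h$ vary, and use independent parameters $q_i=e^{-\tau_i}$ for
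the factors. The function $f^1$ of a line bundle is a character times a
product of Bessel functions $2K_{w_i\lambda}(2q_ie^{-\pi ik_i})$.

\emph{The case $y=0$.} For one factor, the non-equivariant central charge
lifts for all $\tau_i\in\bC$ by \cite[Section 3]{HL2}. The lift is
periodic, and for large $|q_i|$ it is glued from the pairs
$(\cO(k),\cO(k+1))$ at $\mp2q_i$. Where all $|q_i|$ are large, we glue the
products of these pairs at the points $\sum\pm2q_i$, after removing the
common factor $\prod|q_i|^{-1/2}$. We use parallel straight paths, not
nearly parallel to any $q_i$. Two products are orthogonal unless one lies
weakly above the other in every factor. So these decompositions are related
by transport, and objects at distance much less than $\min|q_i|$ are
orthogonal and may be put in one block.

Next let $\Re\tau_l=-a+l\log3$ for $l\ne i$, with $a$ large, and let
$-a/2\le\Re\tau_i\le a^2$. Here we glue $2^{n-1}$ blocks $D^b(\bP^1)$. All
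these regions form a connected tube whose convex hull is $\bC^n$, so the
lift exists everywhere by Bochner's theorem. It is invariant under the
connected group $T$, and induces a lift on $[X/\mu_d]$ \cite{MMS}. The
support property follows from \eqref{eq:masshom}.

\emph{All $y$.} The lift extends to small $y$. We enlarge this region along
the line $\Re\tau_i=t+i\log3$. As $t\to+\infty$, Lemma \ref{lem:der} and
the equations $\partial_{\tau_i}^2Z=4q_i^2Z$ at $y=0$ give
$\|v\|\le e^{o(t)}$. So the lift extends to $|y|\le e^{-t/2}$, since $d$ is
large. As $t\to-\infty$, use
\[
 Z(\cO)=\frac1d\int\exp\Bigl(-\sum2q_i\cosh x_i-ye^{-\sum w_ix_i/d}\Bigr)dx
\]
and its translates. For $|y|\le\eps e^{-t}$ the saddle stays
nondegenerate, and $\log Z$ changes by $O(|y|)+o(1)$ on the product
collection. So the lift extends to this region, glued from the blocks
$\langle E\otimes N^k\rangle_{k\bmod d}$. The convex hull is again
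everything, and we get an entire lift. It is $\eps$-good for small $y/q$.
The components of $\vZ$ are derivatives of $Z$ in $b$ and the $\tau_i$, so
Lemmas \ref{lem:ode}(b) and \ref{lem:der}(a) give the bound on $\|\vZ\|$.

\emph{Identification.} Fix a real $h$ near this line such that different
rings of one level have different radii. By Lemma \ref{lem:good}, $\sigma$
is good for large generic $y/q$. Each eigenvalue carries one object,
because this holds for small $y/q$, where $\otimes N$ permutes the $d$
objects of a block and the $d$ nearby eigenvalues cyclically. We identify
the objects one ring at a time, starting from the outside.

Suppose that the rings outside that of $p$ are identified, and let $j$ be
the level of $p$. The blocks of level at most $j$ generate $D^b(Y_j)$. Take
parameters for which $\lambda_{p,k}$ is nearly positive, and let $E$ be the
object at the corresponding eigenvalue, with a radial path. The period of
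$H_j$ does not move the rings of level $j$. Hence $E\otimes H_j\cong E$,
and $E$ is supported over one point of $\bar Y_j$. The period of $N$
rotates these rings by one step. Hence $E,\dots,E\otimes N^{D-1}$ belong to
disjoint paths and form an exceptional collection.

Filter the Grothendieck group by the growth of $Z(\xi_\zeta)$. The
dimensions of this filtration are given by the eigenvalues. By the upper
bounds in Lemma \ref{lem:asym}(a), the step containing $[E]$ is spanned by
$[E_{p,k}]$ and classes from the rings already identified. The coefficient
of $[E_{p,k}]$ is nonzero and $E$ is supported over one point, so
$E\in\cD_p$ and $[E]=\pm[E_{p,k}]$. By Lemma \ref{lem:lef}, $E$ is a shift
of $E_{p,k}$. Thus the decomposition is the window decomposition, and Lemma
\ref{lem:path} applies.
\end{proof}

\section{Crossing the walls at large volume}\label{sec:wall}

For each fixed point $p$ of $X$, the product of lines $X'$ with weights
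$w_{p,1},\dots,w_{p,n}$ has a fixed point with the same weights. We take
$d$ large enough for $X$ and for all these $X'$.

\begin{proposition}\label{prop:large}
For suitable $\nu_p$, the standard lift for $X$ extends periodically to all
$y\in\bC$ when $\Re\tau$ is large.
\end{proposition}

We run the following induction first for each $X'$, with the $\nu_p$ of
Proposition \ref{prop:lines}, and then for $X$. The hypothesis is that
$V_{j-1}$ has a periodic lift on a region $\Re s_{j-1}\ge A$,
$\Re s_j\le-A$, such that for bounded imaginary parts
\begin{equation}\label{eq:ind}
 \|v\|\le K,\qquad\dist(\sigma,\sigma^0)\le K\log\Re\tau
\end{equation}
with $\sigma^0$ fixed and tame. It is empty for $j=1$. By Lemma
\ref{lem:der}(a) with $A=0$, both $N$ and $L$ are small deep inside this
region.

\begin{lemma}\label{lem:unique}
Let $p$ have level $j$. Deep inside the region, the lift of $V_{j-1}$
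restricts to the objects supported on $P_p^-$. Up to an even shift, the
restriction depends only on $s_p$ and the weights at $p$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:bayer}, the lift restricts to the objects supported on
$P_p^-$, and to those supported at any point $x$. A semistable object at
$x$ has no maps of negative degree to its twists by powers of $N$, so it is
a shifted sheaf. Two sheaves at $x$ have a nonzero map after such a twist,
and their central charges have the same argument. Hence all sheaves at $x$
are semistable of one phase $\phi_x\in n/2+2\bZ$.

This phase is independent of $x$. Indeed, any two points lie on a connected
curve cut out by sections of a fixed power of $H_{j-1}\otimes H_j$. Each
component of the curve lies in the support of a cohomology sheaf $H^a(E)$
of an HN factor $E$ of the Koszul complex. By Lemma \ref{lem:bayer}, $E$ is
supported on the curve. Let $\phi$ be its phase, and let $s$ be a further
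section through a point $x$ of the component, containing no component. Then
$E\otimes C_s\in\cP[\phi,\phi+1]$ has finite support and nonzero $H^a$ at
$x$. So $\phi_x-a\in[\phi,\phi+1]$, and $\phi_x$ is constant.

Now let $\cP$ and $\cP'$ be two restrictions with the same weights and
$s_p$. Their central charges agree. After an even shift they agree on
objects with finite support. Choose sections $s_1,\dots,s_m$ of a power of
$N^{-1}$ on the linear model, without common zeros. Let $\cK_k$ be the
class of objects on which $s_1,\dots,s_k$ are zero. It is closed under both
truncations, and $\cK_m=0$. We show by descending induction that $\cP$ and
$\cP'$ agree on $\cK_k$.

Put $C=C_{s_{k+1}}$. Let $E\in\cK_k\cap\cP(>c+1)$, and let $A\to E\to B$ be
its $\cP'$-truncation at $c$. Since $E\otimes C\in\cK_{k+1}$, it lies in
$\cP'(>c+1)$, and so does $A\otimes C[1]$. But
$B\otimes C\in\cP'(\le c+1)$. Hence $B\otimes C=0$, and $B$ has finite
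support. Then $\Hom(E,B)=0$, so $B=0$. By symmetry the slicings are at
distance at most one on $\cK_k$. If $E\in\cK_k\cap\cP(\phi)$, its part in
$\cP'(>\phi)$ therefore lies in both $\cP'(\phi,\phi+1]$ and
$\cP(\phi-1,\phi]$. Its central charge forces it to vanish. By symmetry
again, $\cP(\le\phi)=\cP'(\le\phi)$ on $\cK_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
We lift $W_j$ and then $V_j$. We use the coordinates $s=s_j$ and $\tau$,
whose periods are $N$ and $H=H_j$.

\emph{Step 1: before the wall.} Let $S$ be large and $\Re s\le-S$. By Lemma
\ref{lem:asym}(c), we can glue the lift of $V_{j-1}$ and the rings of level
$j$ to a lift of $W_j$, wherever $\log\Re\tau\ll r_j$. Since $W_j$ is a
polynomial in $\tau$, Lemma \ref{lem:der}(a) shows that its
$\tau$-derivatives are small at $\Re s_{j-1}=2|\Re s|$. Lemma
\ref{lem:flow} extends the lift to all larger $\Re\tau$, with
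\[
 \|v\|\le e^{Kr_j},\qquad\dist(\sigma,\sigma^0)\le K(r_j+\log\Re\tau).
\]
On $\Re s=-S$ we also have $\|\partial_\tau W_j\|\le K/\Re\tau$.

As long as $H$ is small, the lift restricts to $\cD_p$ for each $p$ of
level $j$. The restriction does not depend on $\tau$, because its central
charge does not. At a point where the lift is split, Lemma \ref{lem:unique}
shows that the restriction is determined by the weights, $s_p$ and $\nu_p$.
For $X$, we choose $\nu_p$ so that it agrees with the restriction for $X'$,
up to an even shift.

\emph{Step 2: comparison with $Z$.} For large $\Re\tau$, cover the
$b$-plane by slight enlargements of the strips
\[
 B_i=\{r_i\le\sqrt{\Re\tau}\le r_{i+1}\},\qquad0\le i\le\ell .
\]
On $B_0$ we have the standard lift. On $B_j$ we glue the lift of $W_j$ and
the rings of higher level to a lift of $Z$. Lemma \ref{lem:asym}(a), (b)
give the hypotheses of Proposition \ref{prop:glue}. For $\Re s\le-S$ this
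follows from the bounds of Step 1, since $r_{j+1}\ge e^{\delta\Re\tau}$
there. For $\Re s\ge-S$ it follows from \eqref{eq:ind}, once that is known
for $W_j$. The lifts on $B_{j-1}$ and $B_j$ agree: at a point of the
overlap with general imaginary parts, both are split along the same
decomposition, with nearby stability conditions on the blocks.

\emph{Step 3: the estimate needed on the wall.} Fix $S'$. We shall continue
the lift of $W_j$ to $-S\le\Re s\le S'$ for all large $\Re\tau$, with
\begin{equation}\label{eq:uniform}
 \|\partial_sW_j\|\le K,\qquad K\text{ independent of }\tau .
\end{equation}
While \eqref{eq:uniform} holds, masses change by bounded factors, so
\eqref{eq:ind} persists. Since $\partial_\tau W_j$ is a polynomial in $s$,
interpolation from the line $\Re s=-S$ gives
$\|\partial_\tau W_j\|=O(1/\Re\tau)$. So $H$ stays small.

\emph{Step 4: the wall for $X'$.} Here the glued lift of Step 2 is the
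entire lift of Proposition \ref{prop:lines}. Suppose that we have reached
$s_0$, and put $t=\Re\tau$. Fix the windows at $s_0$, and lift the
restriction of $Z$ itself to $D^b(Y_j)$, starting next to the lift of
$W_j$.

Whenever this lift is at distance $O(t)$ from $\sigma^0$, it glues with the
outer rings to the entire lift. By \eqref{eq:norm} we then have
$\|\vZ\|\le e^{Kt}$ on $D^b(Y_j)$. By Lemmas \ref{lem:ode}(c) and
\ref{lem:asym}(a) and Hadamard's inequality, $|v|\le e^{Kt}|\vZ|$ on
$K(Y_j)$. So in this situation
\begin{equation}\label{eq:apriori}
 \|v\|\le e^{K_0t}
\end{equation}
for large $t$, with a fixed $K_0$.

Let $\varrho\le1$ be the largest radius such that the lift exists on
$|s-s_0|<\varrho$ with $\|v\|\le e^{(K_0+1)t}$. Apply Lemma
\ref{lem:asym}(d) with $K'=K_0+2$. The functions in a finite-dimensional
space satisfy a common monic differential equation with holomorphic
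coefficients on a closed disc. The error is negligible in norm, so Lemma
\ref{lem:der}(a) gives
\[
 \|\partial_sZ\|\le K/(\varrho-|s-s_0|).
\]
Hence the distance is $O(t)$ up to the radius $\varrho-e^{-(K_0+K)t}$, and
\eqref{eq:apriori} holds there. If $\varrho<1$, the deformation theorem
continues the lift beyond $\varrho$ with $\|v\|\le2e^{K_0t}$, a
contradiction. Thus $\varrho=1$, and $\|\partial_sZ\|\le K$ for
$|s-s_0|\le1/2$. By Lemma \ref{lem:asym}(b), the same holds for $W_j$.
Finitely many such steps and periodicity give \eqref{eq:uniform}.

Since $S'$ is arbitrary, restriction gives a periodic family of stability
conditions on $\cD_p$ for all $s\in\bC$. We call it the \emph{local
family}. It satisfies \eqref{eq:masshom}, locally uniformly in $s$.

\emph{Step 5: the wall for $X$.} While $H$ is small, the restriction to
$\cD_p$ is the local family, by Step 1 and uniqueness of lifts. Let
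$F\in\cD_p$. Choose sections of a power of $H$ which are zero on $F$ and
have finitely many common zeros in $\bar Y_j$, and let $\Lambda$ be their
Koszul complex. For any $E\in D^b(Y_j)$, the space $\Ext^*(F,E)$ is a
summand of $\Ext^*(F,E\otimes\Lambda)$. Only the summand of
$E\otimes\Lambda$ in $\cD_p$ contributes, and its mass is at most $Km(E)$.
The mass-Hom bound for the local family gives
\begin{equation}\label{eq:local}
 \dim\Ext^*(F,E)\le Km(E),\qquad K\text{ independent of }\tau .
\end{equation}
So $W_j-V_j$ and its derivative in $s$ have bounded norm.

Decompose the restriction of $E$ to $P_p^+$ along a full exceptional
collection. By \eqref{eq:local} the multiplicities are at most $Km(E)$, so
$m(E\otimes F)\le Km(E)$ for each $F\in\cD_p$. Away from the $P_p^+$, some
power $N^e$ descends to an open subset of $\bar Y_j$, on which $H$ is
ample. Hence $N^e$ lies in the thick subcategory generated by the $\cD_p$
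and the powers of $H$, and $m(E\otimes N^e)\le Km(E)$. This bounds the norm
of $V_j$ at $s+2\pi iek$ for $0\le k\le n$. As $V_j$ is a polynomial of
degree at most $n$, we get \eqref{eq:uniform}. By Step 3, $H$ stays small
if $\Re\tau$ is large, and the lift continues to $\Re s=S'$.

\emph{Step 6: after the wall.} On $\cD_p$, the central charge satisfies a
hypergeometric equation in $s$. As $\Re s\to+\infty$ it tends to
\[
 \prod_{w>0}\prod_{k=0}^{w-1}(w\partial_s+k)\,W_j=0,
\]
whose exponents $\lambda$ lie in $(-1,0]$. By Lemma \ref{lem:der}(b), for
semistable $E$ and bounded $x$,
\[
 \frac{W_j(E)(s+x)}{W_j(E)(s)}=\sum_\lambda\rho_\lambda e^{\lambda x}+o(1),
 \qquad\rho_\lambda\ge0,\quad\sum\rho_\lambda=1 .
\]
Hence $\otimes N$ changes masses by a factor $1+o(1)$, and
$\otimes N^{-1}$ lowers phases by at most $o(1)$. By Lemma
\ref{lem:bayer}(a), a globally generated power of $N$ does not lower
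phases. So $\otimes N$ changes phases by $o(1)$. Putting $x=2\pi i$, we
find $\rho_0=1-o(1)$. Thus $\|\partial_sW_j\|\to0$ on $\cD_p$, and the
mass-Hom constants of the local family are $e^{o(\Re s)}$.

It follows from \eqref{eq:local} that $\|W_j-V_j\|$ is small on
$S'/2\le\Re s\le S'$, if $S'$ and then $\Re\tau$ are large. So $V_j$ lifts
there. If $j=\ell$, it is independent of $b$. Otherwise Lemma
\ref{lem:der}(a) shows that its derivatives in the direction of $H_{j+1}$
are small in the middle of this strip. Lemma \ref{lem:flow} extends the
lift to a region $\Re s_j\ge A$, $\Re s_{j+1}\le-A$, with \eqref{eq:ind}.
Masses do not drop by more than a factor $2$, so $W_j$ remains a small
perturbation of $V_j$ and lifts as well. This completes the induction.

Step 2 now lifts $Z$ for all $b$. Since $N^d$ is trivial on $[X/\mu_d]$,
the lift depends only on $y$ and $\tau$. Near $y=0$ it is a small
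perturbation of the lift of $V_\ell$, so it extends to $y=0$.
\end{proof}

\section{Exceptional collection and Stokes matrix}\label{sec:proof}

We have lifted $Z$ for all $y$ when $\Re\tau$ is large, and for large $|y|$
when $\tau$ is arbitrary. By Corollary \ref{cor:stein} and Hartogs'
theorem, we obtain:

\begin{theorem}\label{th:lift}
The central charge \eqref{eq:Z} lifts to a periodic holomorphic map from
the whole $(y,\tau)$-plane to the space of stability conditions on
$[X/\mu_d]$.
\end{theorem}

For $|y|\ge Ke^{K|q|}$, the bound \eqref{eq:bound} follows from
\eqref{eq:norm} and Lemma \ref{lem:asym}(a). For smaller $y$ it follows
from Corollary \ref{cor:stein}. So the lift is good at every generic point,
by Lemmas \ref{lem:path} and \ref{lem:good}.

\begin{proof}[Proof of Theorem \ref{th:main}]
(1) Let $q=1$ and let $y$ be small. By flatness of the system in Lemma
\ref{lem:ode}, each eigenvalue $u$ satisfies
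$du=\lambda\,db+c_1\,d\tau$. At $y=0$ we have $\lambda=0$, and $c_1$ and
$\Sigma$ tend to their values $\kappa$ and $\Sigma_0\ne0$ at a point of the
spectrum of non-equivariant quantum cohomology. By \eqref{eq:spec},
\[
 u=-\kappa-y\,\Sigma_0^{1/d}+o(y).
\]
Take a nearby generic point. The blocks in a small disc about $-\kappa$
generate a subcategory $\cA_\kappa$, and the $\cA_\kappa$ form a
semiorthogonal decomposition of $D^b([X/\mu_d])$. Divide each disc into $d$
equal sectors whose sides avoid the directions of the
$-y\Sigma_0^{1/d}$. Let $\cC_\kappa$ be generated by the blocks in the first
sector, with paths leaving the disc through that sector. It has a full
exceptional collection.

Rotating $y$ by $2\pi/d$ carries the eigenvalues in each sector to the next
sector. By periodicity, it acts on the category by $N^{\pm1}$. Hence
$\cA_\kappa$ is invariant under $\otimes N$, and
\[
 \cA_\kappa=\langle\cC_\kappa,\ \cC_\kappa\otimes N^{\pm1},\ \dots,\
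 \cC_\kappa\otimes N^{\pm(d-1)}\rangle .
\]
For equivariant objects $E$ and $F$ we have
\[
 \Ext^*_X(E,F)=\bigoplus_{k\bmod d}\Ext^*_{[X/\mu_d]}(E\otimes N^k,F).
\]
So the forgetful functor is fully faithful on each $\cC_\kappa$, and the
images are semiorthogonal. They generate $D^b(X)$, because every object is
a summand of one which is equivariant. Their exceptional collections
together form a full exceptional collection on $X$.

(2) Consider the big equivariant quantum product at $q=1$, over
$\bC[[\lambda,t]]$, where $t$ are the flat coordinates. Let $\Delta$ be the
discriminant of its trace form. At $t=0$ the discriminant is homogeneous in
$(\lambda,q)$ and nonzero at $q=0$, so $\Delta\ne0$. The eigenvalues of
multiplication by the $\partial/\partial t^a$ define closed one-forms
$\theta_i$. The shift operator commutes with the big quantum connection
\cite[Section 3]{Ir2}. To first order in $z$ this says
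\[
 \partial_\lambda\theta_i=\pm d\log\Sigma_i ,
\]
where $\Sigma_i$ are the eigenvalues of the big Seidel element. This
element is a unit in a finite algebra over $\bC[[\lambda,t]]$, so it has a
logarithm, which we regard as a vector field in $t$. Then
$\vartheta=\partial_\lambda\mp\log\Sigma$ preserves all $\theta_i$, and
hence the product. Therefore $\vartheta\Delta$ is a multiple of $\Delta$.
If $\Delta$ vanished to order $k>0$ along $\lambda=0$, then
$\vartheta\Delta$ would vanish to order exactly $k-1$. So
$\Delta|_{\lambda=0}\ne0$.

(3) If the $\kappa$ are distinct, each $\cC_\kappa$ is generated by one
object $E_\kappa$. For small $|y/q|$ we may then regard $\cA_\kappa$ as one
block at $-\kappa q$, for all arguments of $y$ and $q$. Take the
$E_\kappa$ attached to the horizontal system at an admissible value of
$\arg q$. When $\arg q$ moves by slightly more than $\pi/2$ in either
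direction, this system is transported to a steep one. By \eqref{eq:norm},
\[
 |Z(E_\kappa)|\le Ke^{-\Re\kappa q+\eps|q|}
\]
on a sector of angle greater than $\pi$, where $\eps\to0$ with $|y/q|$. By
the maximum principle the same bound holds at $y=0$. There $Z(E_\kappa)$ is
the component along $1$ of the solution of \eqref{eq:qde} attached to
$\widehat\Gamma_X\ch(E_\kappa)$. Since $1$ is a cyclic vector for
$c_1\star$, the other components are combinations of its derivatives and
obey the same bound. On such a sector this characterizes the asymptotic
solution for $\kappa$ up to a scalar. The pairing of solutions is the Euler
form \cite{Ir1,GGI}, so $\chi(E_\kappa,E_\kappa)=1$ makes the scalar
$\pm1$. The Stokes matrix is the Gram matrix of the asymptotic basis for
this pairing \cite{GGI}, and so equals $(\chi(E_i,E_j))$.
\end{proof}

\end{document}
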